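\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, mathtools, enumerate, colonequals, fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\to{\longrightarrow}
\def\ara{\operatorname{ara}}
\def\Spec{\operatorname{Spec}}
\def\fraka{\mathfrak{a}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\AA{\mathbf{A}}
\def\PP{\mathbf{P}}
\def\ZZ{\mathbf{Z}}
\def\calH{\mathcal{H}}
\def\calO{\mathcal{O}}

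\begin{document}
\title{Equations for algebraic sets of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every algebraic set of codimension two in affine $n$-space, over any field, is the zero set of $\lfloor n/2\rfloor+3$ polynomials. The same bound holds for ideals of height two in $n$-dimensional regular local rings containing a field. The classical bound is $n$; a conjecture of Lyubeznik predicts $\lfloor n/2\rfloor+1$, and local cohomology shows that this many equations can be needed. The main step is an optimal geometric form of Faltings' vanishing theorem in height two: one can always find $\lfloor n/2\rfloor$ equations whose residual zero set is affine.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
\label{section:introduction}

The \emph{arithmetic rank} $\ara I$ of an ideal $I$ in a noetherian ring $R$ is the least number of equations that define $V(I)$ as a set. If $R$ is a polynomial ring in $n$ variables over a field, then $\ara I\le n+1$ by a theorem of Kronecker, and $\ara I\le n$ by Storch \cite{Storch} and Eisenbud-Evans \cite{EE}; the bound $n$ also holds in any local ring of dimension $n$. Lower bounds come from cohomology: the modules $H^i_I(R)$ vanish for $i>\ara I$, and Artin's vanishing theorem gives a similar constraint on the topology of the complement of $V(I)$. These obstructions are by now well understood, and the theory of perverse sheaves accounts for much of their structure \cite{BBLSZ}. It is much less clear whether equations exist once the obstructions vanish.

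For ideals of small height the two sides are far apart. Suppose that $R$ is a polynomial ring as above, or a regular local ring of dimension $n$ containing a field, and that the minimal primes of $I$ have height at most $t$. Faltings \cite{Faltings} proved that
\[
H^i_I(R)=0\qquad\text{for } i>n-\Big\lfloor\frac{n-1}{t}\Big\rfloor,
\]
and Lyubeznik showed that this is sharp \cite{Ly:high} and proved its \'etale analog \cite{Ly:etale}; see also \cite{HL}, and \cite{Batavia} for unramified mixed characteristic. Lyubeznik conjectured that equations are responsible for this vanishing, namely that
\[
\ara I\ \le\ n-\Big\lfloor\frac{n-1}{t}\Big\rfloor
\]
for every ideal of pure height $t$ in the polynomial ring; see \cite[\S2]{Barile}. In the first nontrivial case, $t=2$, the prediction is that $\lfloor n/2\rfloor+1$ equations suffice. The purpose of this paper is to prove this case of the conjecture up to two additional equations.

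\subsection*{Results}

Our main theorem places no condition on the singularities of $V(I)$, or on the characteristic.

\begin{theorem}[Half as many equations in height two]
\label{thm:main}
Let $R$ be a ring of dimension $n\ge2$ which is a polynomial ring over a field, a regular local ring containing a field, or a complete unramified regular local ring of mixed characteristic. Let $I$ be a proper ideal whose minimal primes have height at most $2$. Then:
\begin{enumerate}[\quad\rm(1)]
\item There exist $f_1,\dots,f_{\lfloor n/2\rfloor}\in I$ such that the scheme $V(f_1,\dots,f_{\lfloor n/2\rfloor})-V(I)$ is affine.
\item One has $\ara I\le\lfloor n/2\rfloor+3$.
\end{enumerate}
\end{theorem}

For every $n$, the number of equations in (1) is optimal, and there are ideals as in the theorem with $\ara I\ge\lfloor n/2\rfloor+1$ (Example~\ref{ex:sharp}). Thus the largest arithmetic rank of an ideal of pure height two in $n$ variables lies between $\lfloor n/2\rfloor+1$ and $\lfloor n/2\rfloor+3$. Part (1) implies the height two cases of the theorems of Faltings and Lyubeznik, by the same argument for coherent and for \'etale cohomology (\S\ref{ss:vanishing}).

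Earlier improvements on the bound $n$ require special hypotheses. They apply, for instance, to curves in characteristic $p$ \cite{CN}, to local complete intersections (see \cite{Ly:AJM} and the references there), and to monomial ideals, for which the conjectured bound is known in the local ring at the origin over an infinite field \cite{Ly:monomial}, and in the polynomial ring when $t\le3$, see \cite[\S2]{Barile}.\footnote{The summary in \cite{Barile} states the local result without the word ``monomial.'' Without that hypothesis, the case $n=3$, $t=2$ would assert that every curve singularity in three-space is a set-theoretic complete intersection.} Whether $n-1$ equations suffice for every non-maximal prime ideal is listed as an open problem in \cite{HR}; Theorem~\ref{thm:main} answers this for primes of height two when $n\ge7$. To our knowledge, no bound of the form $(1-\varepsilon)n$ was previously available for arbitrary ideals of any fixed height $t\ge2$.

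We do not prove the conjecture with its exact constant, and we do not treat heights $t\ge3$. Our equations are typically not homogeneous, even if $I$ is.

The proof has three ingredients:
\begin{enumerate}[\quad\rm(1)]
\item A local criterion for affineness. Call a hypersurface containing $V(I)$ \emph{good} at a point if, up to a finite cover, each of its branches there meets $V(I)$ in a set containing a principal divisor. If every point of $V(I)$ is good for at least one of several hypersurfaces, then their residual intersection is affine, and three more equations remove it --- (\S\ref{section:affine}).

\item After a finite cover, $V(I)$ is a union of closed sets, each defined by two equations. This is a form of the classical reduction to the diagonal --- (\S\ref{section:split}).

\item Given any closed subset $T\subset V(I)$, there is a single hypersurface that is good on $T$ away from codimension \emph{two} in $T$ --- (\S\ref{section:key}).
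\end{enumerate}
The third ingredient is the heart of the paper, and the source of the factor $1/2$. A hypersurface that is good at the generic points of $T$ is easy to find, but it only recovers a bound of the size of Kronecker's. To reach the points of codimension one as well, we interpolate all the pairs of equations from (2) by a single pair of polynomials in one variable, and take their resultant.

\subsection*{Notation}

All rings are commutative and noetherian. The \emph{dimension} of a point $\frakq\in\Spec R$ is $\dim R/\frakq$, and a closed set of negative dimension is empty. We write $D(I)$ for the complement of $V(I)$. Besides ordinary prime avoidance, we use its coset form \cite[Theorem~124]{Kaplansky}: if $(a)+\fraka$ is contained in none of finitely many primes, then some element of $a+\fraka$ lies outside all of them.

\section{Affine residual schemes}
\label{section:affine}

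In this section, we explain how to recognize that a residual scheme is affine, and how to remove such a scheme with a bounded number of equations.

\subsection{A local criterion for affineness}

We use three standard facts about noetherian schemes. A morphism of finite type is affine if its base change to each local ring of the target is affine \cite[IV, 8.10.5]{EGA}. A proper scheme over a local ring whose closed fiber is finite is itself finite \cite[III, 4.4.11]{EGA}. The target of a finite surjective morphism is affine if the source is affine (Chevalley's theorem, \cite[II, 6.7.1]{EGA}).

\begin{definition}[Good points]
\label{def:good}
Let $V\subset\Spec R$ be closed, and let $\phi\colon Y\to\Spec R$ be a proper morphism. We say that $\phi$ is \emph{good} at a point $\frakq\in V$ if the fiber $\phi^{-1}(\frakq)$ is finite and, for each point $h$ of this fiber, there is an element $\zeta$ of the maximal ideal of $\calO_{Y,h}$ such that the subset $V(\zeta)\subset\Spec\calO_{Y,h}$ maps into $V$.
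\end{definition}

\begin{proposition}[Good points are not an obstruction to affineness]
\label{prop:criterion}
Let $V\subset\Spec R$ be closed, and let $\phi_i\colon Y_i\to\Spec R$, for $1\le i\le k$, be proper morphisms. Assume that at each point of $V$ at least one $\phi_i$ is good. If $W$ is a closed subscheme of $\Spec R-V$ whose underlying set is contained in every $\phi_i(Y_i)$, then $W$ is affine.
\end{proposition}

\begin{proof}
It suffices to show that $W_\frakq\colonequals W\times_R\Spec R_\frakq$ is affine for each prime $\frakq$. We use induction on the height of $\frakq$. If $\frakq\notin V$, then $W_\frakq$ is closed in $\Spec R_\frakq$, so assume that $\frakq\in V$. By induction, the morphism $W_\frakq\to\Spec R_\frakq$ is affine over the punctured spectrum.

Choose $i$ with $\phi_i$ good at $\frakq$, and set $Y\colonequals Y_i\times_R\Spec R_\frakq$. Then $Y$ is finite over $R_\frakq$, and $W\times_RY\to W_\frakq$ is finite and surjective. By Chevalley's theorem, it is enough to show that $W\times_RY\to Y$ is an affine morphism, and this can be tested after base change to $\calO\colonequals\calO_{Y,h}$ for the closed points $h$ of $Y$.

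Take $\zeta\in\calO$ as in Definition~\ref{def:good}. Since $W$ is disjoint from $V$, we have
\[
W\times_R\Spec\calO\ =\ W\times_R\Spec\calO[1/\zeta].
\]
The only point of $\Spec\calO$ over $\frakq$ is the closed point, at which $\zeta$ vanishes. Hence $\Spec\calO[1/\zeta]$ maps into the punctured spectrum of $R_\frakq$. The right hand side is therefore affine over $\Spec\calO[1/\zeta]$, and so it is an affine scheme.
\end{proof}

\subsection{Three equations for an affine complement}

The next proof is related to the use of Cramer's rule by Barile and Terai \cite{BT} to shorten systems of equations for Stanley-Reisner ideals.

\begin{proposition}
\label{prop:three}
Let $I$ be an ideal of a ring $A$ such that $D(I)$ is affine. Then $\ara I\le3$.
\end{proposition}

\begin{proof}
It suffices to show that if $I$ is generated by $s\ge4$ elements, then $\ara I\le s-1$. The hypothesis passes to quotients of $A$, so after killing $s-4$ generators we may assume that $I=(a,b,c,d)$. Write $D(I)=\Spec B$. Then $IB=B$, and we must find three elements in the image of $I\to B$ that generate the unit ideal. The cokernel $H^1_I(A)$ of $A\to B$ is $I$-power torsion. Thus, for each $\beta\in B$, the set $I^e\beta$ lies in the image of $I$ for $e\gg0$.

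Choose $\tau\in(a,b)B$ with $1-\tau\in(c,d)B$. Choose $N\ge1$ such that $\tau a^N$ and $\tau b^N$ lie in the image of $I$, and write
\[
\tau^{2N}=ua^N+vb^N\qquad\text{with } u,v\in B.
\]
Finally, choose $M\ge1$ such that $uc^M$ and $vd^M$ lie in the image of $I$. The elements
\[
h_1\colonequals\tau a^N+c^M,\qquad h_2\colonequals\tau b^N+d^M,\qquad h_3\colonequals uc^M+vd^M
\]
then lie in the image of $I$, and satisfy $uh_1+vh_2-h_3=\tau^{2N+1}$. A prime of $B$ containing all three would contain $\tau$, hence $c$ and $d$, and hence $1-\tau$. So they generate the unit ideal.
\end{proof}

\section{Ideals of height two up to finite covers}
\label{section:split}

Here we isolate the only property of height two ideals that will be needed later, and verify it for the rings in Theorem~\ref{thm:main}.

\begin{definition}[Virtually split ideals]
\label{def:split}
An ideal $I$ of a domain $R$ is \emph{virtually split} if there exist a module-finite extension domain $S$ of $R$ and elements $x_1,y_1,\dots,x_m,y_m\in S$, with $m\ge1$, such that
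\[
V(IS)=V(x_1,y_1)\cup\dots\cup V(x_m,y_m).
\]
\end{definition}

This condition depends only on the radical of $I$, and it holds for ideals with two generators.

\begin{lemma}
\label{lem:permanence}
Let $R$ be a domain.
\begin{enumerate}[\quad\rm(1)]
\item If $I\subset R$ is virtually split and $R\to R'$ is any homomorphism of domains, then $IR'$ is virtually split.
\item A finite intersection of virtually split ideals of $R$ is virtually split.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ is a module-finite extension of $R$, then $S\otimes_RR'$ has a prime lying over the zero ideal of $R'$. The quotient by this prime is a module-finite extension domain of $R'$ that receives a map from $S$, which proves~(1). The same construction shows that any two module-finite extension domains of $R$ map to a third, which proves~(2).
\end{proof}

\begin{lemma}[Reduction to the diagonal]
\label{lem:diagonal}
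Let $B$ be a normal domain, and let $\frakp\subset B[u,v]$ be a prime such that $B\to B[u,v]/\frakp$ is injective and finite. Then $\frakp$ is virtually split.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $B$, and let $L$ be the normal closure over $K$ of the residue field $\kappa(\frakp)$. Let $(\alpha_j,\beta_j)$, for $1\le j\le m$, be the images of $(u,v)$ under the $K$-embeddings of $\kappa(\frakp)$ in $L$. These elements generate a module-finite extension $B'$ of $B$ with fraction field $L$. Set $S\colonequals B'[u,v]$.

Each prime $(u-\alpha_j,v-\beta_j)$ of $S$ contains $\frakp$. Conversely, since $B[u,v]$ is normal, the going-down theorem shows that a minimal prime of $\frakp S$ contracts to $\frakp$. Such a prime meets $B$, and hence $B'$, in zero. It is therefore a point of $\AA^2_L$ lying over the closed point $\frakp$ of $\AA^2_K$, and so it is one of the points $(\alpha_j,\beta_j)$.
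\end{proof}

\begin{proposition}
\label{prop:split}
For $R$ and $I$ as in Theorem~\ref{thm:main}, the ideal $I$ is virtually split.
\end{proposition}

\begin{proof}
Since $R$ is factorial, Lemma~\ref{lem:permanence}\,(2) reduces us to the case of a prime $\frakp$ of height two.

\emph{Polynomial rings}: Let $R=K[z_1,\dots,z_n]$. By the usual proof of Noether normalization, after applying a triangular automorphism of $R$ we may assume that $R/\frakp$ is finite over $B\colonequals K[z_1,\dots,z_{n-2}]$. The map $B\to R/\frakp$ is injective for reasons of dimension, so Lemma~\ref{lem:diagonal} applies.

\emph{Regular local rings containing a field}: By Lemma~\ref{lem:permanence}\,(1) and the previous case, it is enough to show that $\frakp$ is extended from a prime of height at most two in a polynomial ring over the prime field $K$. Choose generators $g_1,\dots,g_s$ of $\frakp$ such that $g_1,g_2$ generate $\frakp R_\frakp$, and choose $h\notin\frakp$ with $hg_i\in(g_1,g_2)$ for all $i$. By Popescu's theorem \cite{Popescu}, $R$ is a filtered colimit of smooth $K$-algebras, so these elements and relations come from a smooth $K$-algebra $R_0$. Let $\frakp_0$ be a minimal prime of $(g_1,\dots,g_s)R_0$ contained in the contraction of $\frakp$. Then $\frakp_0R=\frakp$. Since $h\notin\frakp_0$, the prime $\frakp_0$ is minimal over $(g_1,g_2)$, and so has height at most two.

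We now use the following part of Gabber's presentation lemma, see \cite[Theorem~3.1.1]{CTHK} for infinite fields and \cite[Theorem~1.1]{HK} for finite fields: if $Z$ is a proper closed subvariety of a smooth connected variety, then each closed point of $Z$ has a neighborhood with an \'etale morphism $\Phi$ to an affine space whose restriction to $Z$ is an immersion. Apply this to $Z=V(\frakp_0)$, at a closed specialization of the image of the closed point of $\Spec R$. Let $\frakp'$ be the prime ideal of the closure of $\Phi(Z)$; it has the same height as $\frakp_0$. As a section of an \'etale morphism is an open immersion, $Z$ is open and closed in $\Phi^{-1}(V(\frakp'))$. Hence $\frakp'R=\frakp_0R=\frakp$.

\emph{Complete unramified regular local rings}: Let $p$ be the residue characteristic, and $C\subset R$ a coefficient ring. If $p\in\frakp$, then $\frakp$ has two generators, because $R/pR$ is factorial. Otherwise, by prime avoidance, there is a regular system of parameters $p,z_1,\dots,z_{n-3},u,v$ of $R$ whose first $n-2$ members are a system of parameters for $R/\frakp$. Then $R/\frakp$ is a module-finite extension of $B\colonequals C[[z_1,\dots,z_{n-3}]]$. Set $\frakp_0\colonequals\frakp\cap B[u,v]$. The subring $B[u,v]/\frakp_0$ of $R/\frakp$ is a domain finite over $B$, so it is complete local and agrees with its completion $R/\frakp_0R$. It follows that $\frakp=\frakp_0R$, and we conclude by Lemmas~\ref{lem:diagonal} and~\ref{lem:permanence}\,(1).
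\end{proof}

\section{Hypersurfaces that are good in codimension one}
\label{section:key}

This section contains the main construction. We first carry it out on a ring in which the ideal is already split, and then descend.

\begin{notation}
\label{not:key}
Let $S$ be a ring, and let $x_j,y_j\in S$ for $1\le j\le m$. Set
\[
X_j\colonequals V(x_j,y_j)\qquad\text{and}\qquad V\colonequals X_1\cup\dots\cup X_m.
\]
Assume that $S$ contains elements $\lambda_0,\dots,\lambda_m$ whose pairwise differences are units. By Lagrange interpolation, given $c,c_1,\dots,c_m\in S$, there is a unique polynomial
\[
[c;c_1,\dots,c_m]\in S[\lambda]
\]
of degree at most $m$ that has coefficient $c$ in degree $m$ and takes the value $c_j$ at $\lambda_j$ for $1\le j\le m$; the same holds over any quotient of $S$.

For $\frakq\in V$, let $J(\frakq)$ be the nonempty set of indices $j$ with $\frakq\in X_j$. Fix a monic polynomial $e_\frakq\in S[\lambda]$ of degree $m$ that is a product of the factors $\lambda-\lambda_j$ with $j\in J(\frakq)$, each occurring at least once.

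For $P,Q\in S[\lambda]$ of degree at most $m$, let $Y(P,Q)\subset\PP^1_S$ be the zero scheme of their homogenizations in degree $m$.
\end{notation}

\begin{theorem}[One equation for two dimensions]
\label{thm:key}
Let $d\ge1$, and let $T\subset V$ be a closed subset of dimension at most $d$. Then there exist $P,Q\in S[\lambda]$ of degree at most $m$ such that:
\begin{enumerate}[\quad\rm(1)]
\item The image of $Y(P,Q)\to\Spec S$ contains $V$.
\item This morphism is good at every point of $T$ outside a closed subset of dimension at most $d-2$.
\end{enumerate}
\end{theorem}

The scheme $Y(P,Q)$ will contain the sets $X_j\times\{\lambda_j\}$. There are two things to arrange, in codimension at most one on $T$: that $Y(P,Q)$ has no other points, and that it satisfies the condition of Definition~\ref{def:good} at these. Over a dense open subset of $T$, the polynomial $Q$ will exclude the other points; at the generic points of the complement, $P$ will do so.

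\subsection{Two local tests}

\begin{lemma}
\label{lem:tests}
Fix $j$ and an integer $M\ge1$. Suppose that
\[
P(\lambda_j)\in(x_j,y_j)^{M+1}\qquad\text{and}\qquad Q(\lambda_j)=ax_j+by_j^M\quad\text{with } a,b\in S.
\]
Let $\frakq\in X_j$, and let $\calO$ be the local ring of $Y(P,Q)$ at the point $(\frakq,\lambda_j)$. Assume one of the following, where $P'$ denotes the derivative of $P$:
\begin{enumerate}[\quad\rm(A)]
\item The elements $x_j,y_j$ are nilpotent in $S_\frakq/(P(\lambda_j),Q(\lambda_j))$.
\item $P'(\lambda_j)\notin\frakq$, and at least one of $a,b$ is not in $\frakq$.
\end{enumerate}
Then there is an element $\zeta$ of the maximal ideal of $\calO$ such that $V(\zeta)\subset\Spec\calO$ maps into $X_j$.
\end{lemma}

\begin{proof}
Write $x=x_j$, $y=y_j$, and $\mu=\lambda-\lambda_j$; all three lie in the maximal ideal of $\calO$. In case (A) take $\zeta=\mu$, since $P(\lambda_j)$ and $Q(\lambda_j)$ vanish in $\calO/\mu\calO$.

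In case (B), the equation $P=0$ in $\calO$ has the form $P(\lambda_j)+\mu\cdot(\text{unit})=0$, so $\mu\in(x,y)^{M+1}\calO$. The equation $Q=0$ then gives
\[
ax+by^M\in(x,y)^{M+1}\calO.
\]
If $a$ is a unit in $\calO$, then modulo $y$ we have $x\in(x^{M+1})$, hence $x=0$; take $\zeta=y$. If $b$ is a unit in $\calO$, then modulo $x$ we have $y^M\in(y^{M+1})$, hence $y^M=0$; take $\zeta=x$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We may assume that $\dim T\ge d-1$, as otherwise $P=Q=0$ will do.

\emph{Step 1: Splitting $T$ into an open and a closed part.} Let $\frakp_1,\dots,\frakp_r$ be the points of $T$ of dimension $d$; possibly $r=0$. Consider the union of the following closed subsets of $T$: the components of dimension less than~$d$; the intersections $V(\frakp_i)\cap V(\frakp_{i'})$ for $i\ne i'$; the intersections $V(\frakp_i)\cap X_j$ for $j\notin J(\frakp_i)$; and, for each $i$, the closure of one point of $V(\frakp_i)$ of dimension $d-1$. This union contains none of the $\frakp_i$. By prime avoidance, there is an element $g\in S$ that vanishes on it and lies in no $\frakp_i$.

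Let $E$ be the set of points of $T\cap V(g)$ of dimension $d-1$. It is finite, since $\dim(T\cap V(g))\le d-1$, and it meets each $V(\frakp_i)$. By construction:
\begin{equation}
\label{eq:open}
\text{each }\frakq\in T\cap D(g)\text{ contains exactly one }\frakp_i,\text{ and then }J(\frakq)=J(\frakp_i).
\end{equation}
Let $\fraka_j$ be the intersection of those $\frakp_i$ with $j\notin J(\frakp_i)$, the empty intersection being $S$. We shall use the following observation twice:
\begin{enumerate}
\item[$(\ast)$] If $Z\subset T\cap X_j$ is closed and disjoint from $E$, then $Z$ has only finitely many points of dimension at least $d-1$. These have dimension exactly $d-1$, and none of them contains $\fraka_j$.
\end{enumerate}
Indeed, $Z$ contains no $\frakp_i$ because $V(\frakp_i)$ meets $E$, so $\dim Z\le d-1$. A point of $Z$ of dimension $d-1$ is not in $E$, so it lies in $D(g)$. By~\eqref{eq:open}, the only $\frakp_i$ that it contains has $j\in J(\frakp_i)$.

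Finally, after adding a multiple of $y_j$ to $x_j$, which does not change $X_j$, we may assume by prime avoidance that $x_j\notin\frakp_i$ whenever $j\notin J(\frakp_i)$. Then $V(\fraka_j+x_jS)$ has dimension at most $d-1$.

\emph{Step 2: The polynomial $Q$.} For $\frakq\in E\cap X_j$, the ideal $(\fraka_j+x_jS)S_\frakq$ is either primary to the maximal ideal or is the unit ideal, so it contains a power of $y_j$. Fix $M\ge1$ such that it contains $y_j^M$, for all such $j$ and $\frakq$. Prime avoidance, applied to the colon ideal $(\fraka_j+x_jS):y_j^M$, gives $h_j,\alpha_j\in S$ with
\[
\alpha_jx_j+h_jy_j^M\in\fraka_j,\qquad\text{and}\qquad h_j\notin\frakq\ \text{ for all }\frakq\in E\cap X_j.
\]
By~\eqref{eq:open}, the ring $(S/\fraka_j)[1/g]$ is the product of the rings $(S/\frakp_i)[1/g]$ with $j\notin J(\frakp_i)$, and the elements $x_j,y_j^{M+1}$ generate its unit ideal. Hence, for some $N\ge1$ independent of $j$, there are $\alpha_j',\beta_j\in S$ with
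\[
\alpha_j'x_j+\beta_jy_j^{M+1}\equiv g^Ne_{\frakp_i}(\lambda_j)\mod\frakp_i\qquad\text{whenever } j\notin J(\frakp_i).
\]
Set $a_j\colonequals\alpha_j+\alpha_j'$ and $b_j\colonequals h_j+\beta_jy_j$. Then
\begin{equation}
\label{eq:bunit}
b_j\notin\frakq\qquad\text{for all }\frakq\in E\cap X_j.
\end{equation}
Thus $(\ast)$ applies to $Z=T\cap X_j\cap V(b_j)$. By prime avoidance, after adding an element of $\fraka_j$ to $a_j$, we have
\begin{equation}
\label{eq:ab}
(a_j,b_j)\not\subset\frakq\qquad\text{for all }\frakq\in T\cap X_j\text{ of dimension at least } d-1.
\end{equation}
Now put
\[
Q_j\colonequals a_jx_j+b_jy_j^M\qquad\text{and}\qquad Q\colonequals[g^N;Q_1,\dots,Q_m].
\]
We have $Q_j\equiv g^Ne_{\frakp_i}(\lambda_j)$ modulo $\frakp_i$ for all $i$ and $j$: this holds by construction if $j\notin J(\frakp_i)$, while both sides vanish if $j\in J(\frakp_i)$. By uniqueness of interpolation,
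\begin{equation}
\label{eq:Q}
Q\equiv g^Ne_{\frakp_i}\mod\frakp_i\qquad\text{for all } i.
\end{equation}

\emph{Step 3: The values of $P$.} Set $L\colonequals M(M+1)+1$. The primes in $E$ are pairwise incomparable, so they are the maximal ideals of the semilocalization of $S$ at $E$. If $\frakq\in E-X_j$, then one of $x_j,y_j$ is invertible at $\frakq$. Using the Chinese remainder theorem in the semilocalization, and clearing denominators, we find $u,v_j,w_j\in S$ such that the elements
\[
P_j\colonequals v_jx_j^{M+1}+w_jy_j^L\ \in\ (x_j,y_j)^{M+1}
\]
satisfy the following, for each $\frakq\in E$:
\begin{equation}
\label{eq:Pj}
u\notin\frakq,\qquad P_j\equiv u\,e_\frakq(\lambda_j)\bmod\frakq\ \text{ for all } j,\qquad v_j\notin\frakq\ \text{ for } j\in J(\frakq).
\end{equation}
Note that for $j\in J(\frakq)$ the congruence is automatic, as both sides vanish.

Let $Z_j$ be the set of $\frakq\in T\cap X_j$ at which $x_j,y_j$ are not both nilpotent in $S_\frakq/(P_j,Q_j)$. It is closed, being the intersection of $T\cap X_j$ with the closure of $V(P_j,Q_j)-X_j$. We claim that $Z_j$ is disjoint from $E$. Let $\frakq\in E\cap X_j$, and compute in $S_\frakq/(Q_j)$. There $y_j^M\in(x_j)$ by~\eqref{eq:bunit}, so $y_j^L\in(y_jx_j^{M+1})$. Since $v_j$ is a unit, $P_j$ is a unit multiple of $x_j^{M+1}$. Hence $x_j$, and then also $y_j$, is nilpotent modulo $P_j$, as claimed.

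\emph{Step 4: The leading coefficient of $P$.} Let $E'$ be the set of points of $Z_1\cup\dots\cup Z_m$ of dimension at least $d-1$. By $(\ast)$, it is a finite set of points of dimension $d-1$, disjoint from $E$. For each $\frakq\in E'$, choose $s_\frakq\notin\frakq$ lying in all the other primes of $E\cup E'$. Set
\[
u'\colonequals u+\sum_{\frakq\in E'}c_\frakq s_\frakq\qquad\text{and}\qquad P\colonequals[u';P_1,\dots,P_m],
\]
where the $c_\frakq\in\{\lambda_0,\dots,\lambda_m\}$ are chosen as follows. The derivative $P'(\lambda_j)$ equals $u'\prod_{1\le i\le m,\,i\ne j}(\lambda_j-\lambda_i)$ plus a term independent of $u'$. So, for given $\frakq\in E'$ and $j$, the condition $P'(\lambda_j)\in\frakq$ depends only on $c_\frakq$, and holds for at most one of its $m+1$ possible values. We may therefore arrange that
\begin{equation}
\label{eq:derivative}
P'(\lambda_j)\notin\frakq\qquad\text{for all }\frakq\in E'\text{ and }1\le j\le m.
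\end{equation}
Since $u'\equiv u$ modulo each prime of $E$, it follows from~\eqref{eq:Pj} that
\begin{equation}
\label{eq:P}
P\equiv u\,e_\frakq\mod\frakq\qquad\text{for all }\frakq\in E.
\end{equation}

\emph{Step 5: Conclusion.} Write $Y=Y(P,Q)$. As $P_j$ and $Q_j$ vanish on $X_j$, the scheme $Y$ contains the closed set
\[
\Delta\colonequals\bigcup_{j=1}^m X_j\times\{\lambda_j\},
\]
which proves (1). Let $\Omega_0$ be the intersection of $T$ with the image of $Y-\Delta$; it is constructible, by Chevalley's theorem on images. For $1\le j\le m$, let $\Omega_j$ be the closed set
\[
\Omega_j\colonequals Z_j\cap\big(V(P'(\lambda_j))\cup V(a_j,b_j)\big).
\]
If $\frakq\in T$ lies outside $\Omega\colonequals\Omega_0\cup\dots\cup\Omega_m$, then the fiber of $Y$ over $\frakq$ consists of the points $(\frakq,\lambda_j)$ with $j\in J(\frakq)$, and each of these satisfies (A) or (B) of Lemma~\ref{lem:tests}. Thus $Y\to\Spec S$ is good at $\frakq$.

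It remains to bound the dimension of $\Omega$. Let $\frakq\in T$ have dimension at least $d-1$. If $\frakq\in V(g)$, then $\frakq\in E$, and by~\eqref{eq:P} the reduction of $P$ modulo $\frakq$ has degree exactly $m$, with roots the $\lambda_j$ for $j\in J(\frakq)$. If $\frakq\in D(g)$, the same is true of $Q$, by~\eqref{eq:open} and~\eqref{eq:Q}. In either case, $Y$ has no point at infinity over $\frakq$, and $\frakq\notin\Omega_0$. Moreover $\frakq\notin\Omega_j$ for $j\ge1$, by~\eqref{eq:ab} and~\eqref{eq:derivative}. So every point of $\Omega$ has dimension at most $d-2$. Since $\Omega$ is constructible, it contains the generic points of its closure. That closure therefore has dimension at most $d-2$, which proves (2).
\end{proof}

\subsection{Descent to a hypersurface}

\begin{corollary}
\label{cor:key}
Let $I$ be a virtually split ideal of a normal domain $R$. Let $d\ge1$, and let $T\subset V(I)$ be a closed subset of dimension at most $d$. Then there exist $f\in I$ and a proper morphism $\phi\colon Y\to\Spec R$ with image $V(f)$ such that $\phi$ is good, relative to $V(I)$, at every point of $T$ outside a closed subset of dimension at most $d-2$.
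\end{corollary}

\begin{proof}
Take $S$ and the pairs $x_j,y_j$ as in Definition~\ref{def:split}. Set $\lambda_0=0$, and for $1\le j\le m$ successively adjoin to $S$ a root $\lambda_j$ of the monic polynomial $\prod_{i<j}(\lambda-\lambda_i)-1$, inside an algebraic closure of its fraction field. We are then in the setting of Notation~\ref{not:key}. Apply Theorem~\ref{thm:key} to the preimage of $T$ in $\Spec S$, which has dimension at most $d$, and let $\phi$ be the composite $Y(P,Q)\to\Spec S\to\Spec R$. Since $\Spec S\to\Spec R$ is finite, the exceptional subset in Theorem~\ref{thm:key}\,(2) has closed image of dimension at most $d-2$, and $\phi$ is good at all other points of $T$.

The image of $Y(P,Q)$ in $\Spec S$ is $V(\rho)$, where $\rho\in S$ is the resultant of the two binary forms of degree $m$. As $R$ is normal, the minimal polynomial $\chi$ of $\rho$ over its fraction field has coefficients in $R$, and $R[\rho]\simeq R[z]/(\chi)$. Since $\Spec S\to\Spec R[\rho]$ is surjective, the image of $V(\rho)$ in $\Spec R$ is $V(\chi(0))$. This set contains $V(I)$ by Theorem~\ref{thm:key}\,(1), so a suitable power $f$ of $\chi(0)$ lies in $I$.
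\end{proof}

\section{Applications to arithmetic rank and local cohomology}
\label{section:applications}

We now assemble the preceding results, and then compare the resulting bounds with those coming from cohomology.

\subsection{The number of equations}

\begin{theorem}
\label{thm:general}
Let $I$ be a proper, virtually split ideal of a normal domain $R$, with $\delta\colonequals\dim R/I$ finite. Set $k\colonequals\lfloor\delta/2\rfloor+1$. Then there exist $f_1,\dots,f_k\in I$ such that $V(f_1,\dots,f_k)-V(I)$ is affine. Consequently, $\ara I\le k+3$.
\end{theorem}

\begin{proof}
Set $T_0\colonequals V(I)$. Suppose that $0\le i<k$, and that a closed subset $T_i\subset V(I)$ of dimension at most $\delta-2i$ has been constructed. Apply Corollary~\ref{cor:key} to $T_i$, with $d=\max\{1,\delta-2i\}$. We obtain $f_{i+1}\in I$, a proper morphism $\phi_{i+1}$ with image $V(f_{i+1})$, and a closed subset $T_{i+1}\subset T_i$ of dimension at most $d-2$ such that $\phi_{i+1}$ is good on $T_i-T_{i+1}$. For $i<k-1$ we have $d=\delta-2i$, so the construction can be continued. For $i=k-1$ we have $d=1$, so $T_k$ is empty.

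Thus at each point of $V(I)$ one of $\phi_1,\dots,\phi_k$ is good, and the first assertion follows from Proposition~\ref{prop:criterion}. The second follows by applying Proposition~\ref{prop:three} to the image of $I$ in $R/(f_1,\dots,f_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $R$ is factorial, we can write $V(I)=V(h)\cup V(I_2)$, where $h\in R$ and $I_2$ is the intersection of the minimal primes of $I$ of height two. If there are no such primes, then $I$ is principal up to radical and both assertions are clear. Otherwise $\dim R/I_2=n-2$, and $I_2$ is virtually split by Proposition~\ref{prop:split}. Theorem~\ref{thm:general} gives $f_1,\dots,f_k\in I_2$, with $k=\lfloor n/2\rfloor$, such that $W\colonequals V(f_1,\dots,f_k)-V(I_2)$ is affine. Then
\[
V(hf_1,\dots,hf_k)-V(I)=W\cap D(h)
\]
is affine as well, and suitable powers of the $hf_i$ lie in $I$. This proves (1), since affineness of a noetherian scheme depends only on its reduction. Part (2) follows from (1) and Proposition~\ref{prop:three}.
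\end{proof}

Theorem~\ref{thm:general} also applies to singular rings, because the class of virtually split ideals is stable under arbitrary base change. For instance:

\begin{corollary}[Maximal minors]
Let $R$ be a normal domain of finite dimension containing a field, and let $I\ne R$ be the ideal of maximal minors of an $a\times(a+1)$ matrix over $R$. Then, regardless of $a$,
\[
\ara I\le\Big\lfloor\frac{\dim R/I}{2}\Big\rfloor+4.
\]
\end{corollary}

\begin{proof}
The ideal $I$ is extended from the ideal of maximal minors of a generic matrix, which is a prime of height two in a polynomial ring. Apply Proposition~\ref{prop:split}, Lemma~\ref{lem:permanence}\,(1), and Theorem~\ref{thm:general}.
\end{proof}

\subsection{Vanishing theorems and sharpness}
\label{ss:vanishing}

An affine residual scheme bounds cohomological dimension almost as well as an empty one.

\begin{proposition}
\label{prop:vanishing}
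Let $I$ be an ideal of a ring $R$, and set $U\colonequals D(I)$. Suppose that $f_1,\dots,f_k\in I$ are such that $W\colonequals V(f_1,\dots,f_k)\cap U$ is affine.
\begin{enumerate}[\quad\rm(1)]
\item $H^i(U,F)=0$ for each $i>k$ and each quasi-coherent sheaf $F$. Hence $H^i_I(R)=0$ for $i>k+1$.
\item If $R$ is of finite type over a separably closed field in which the prime $\ell$ is invertible, then $H^i(U,F)=0$ for each $i>k$ and each perverse $\ZZ/\ell$-sheaf $F$ on $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
The open set $U-W$ is the union of the $k$ affine schemes $D(f_i)$. In both cases it follows that $H^i(U-W,F)=0$ for $i\ge k$, using Artin vanishing \cite[Theorem~4.1.1]{BBDG} in case (2). It remains to see that $H^i_W(U,F)=0$ for $i>k$.

In case (1), the sheaves $\calH^j_W(F)$ vanish for $j>k$. They have no higher cohomology, since each is a filtered union of quasi-coherent sheaves on the infinitesimal neighborhoods of $W$, which are affine. In case (2), let $\iota\colon W\to U$ be the inclusion. Artin vanishing for the inclusions of the $D(f_i)$ and their intersections shows that $\iota^!F\in{}^pD^{\le k}$, and we conclude by Artin vanishing on $W$.
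\end{proof}

Together with Theorem~\ref{thm:main}\,(1), this recovers the height two case of Faltings' theorem, $H^i_I(R)=0$ for $i>\lfloor n/2\rfloor+1$, and of its \'etale counterpart for affine space. It also shows that Theorem~\ref{thm:main}\,(1) cannot be improved, by the following example from \cite{Ly:high}.

\begin{example}[Sharpness]
\label{ex:sharp}
Let $R=K[z_1,\dots,z_n]$ and $k=\lfloor n/2\rfloor$, and set
\[
I\colonequals(z_1,z_2)\cap(z_3,z_4)\cap\dots\cap(z_{2k-1},z_{2k}).
\]
Then $D(I)=(\AA^2-\{0\})^k\times\AA^{n-2k}$, so $H^{k+1}_I(R)=H^k(D(I),\calO)$ is nonzero by the K\"unneth formula. Hence $\ara I\ge k+1$. By Proposition~\ref{prop:vanishing}, no $k-1$ elements of $I$ have an affine residual scheme. Taking $n=4$ and $T=V(I)$, we see in particular that the bound $d-2$ in Theorem~\ref{thm:key} is optimal.
\end{example}

\begin{remark}[Larger height]
The argument of \S\ref{section:split} shows, with only notational changes, that an ideal of height $t$ in a polynomial ring becomes a union of sets defined by $t$ equations on a finite cover. The difficulty for $t\ge3$ is in the descent. One would need $t-1$ equations to make a point good, and the common zero set of the norms of several equations contains components on which the equations vanish on different sheets of the cover. When $t=2$, a single equation suffices at each point, and this problem does not arise.
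\end{remark}

\end{document}
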